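\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{{\mathcal A}_3}
\newcommand{\M}{{\mathcal M}_3}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\GSp}{{\mathrm{GSp}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Serre's Obstruction and Point Counts in Genus Three]
{Serre's Obstruction and the Distribution of Point Counts of Curves of Genus Three}
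\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, asymptotically and uniformly in $t$, the number of curves of
genus~$3$ over a prime field $\FF_p$ with exactly $p+1-t$ points. The answer is a
product of local densities, as predicted by Ballini, Lombardo and Verzobio.
The main point is the cancellation of Serre's obstruction inside isogeny classes,
which we deduce from the behaviour of the Hecke translates of the Siegel modular
form $\chi_{18}$ on the hyperelliptic locus. It follows that for large $p$ every
integer away from the ends of the Weil interval is the number of points of a smooth
plane quartic.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

We prove two theorems about curves of genus $3$ over a large prime field.
The first says that, up to a very thin set of exceptions, Jacobians make up about one
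half of the principally polarized abelian threefolds in every isogeny class
in which three given primes split (Theorem~\ref{cancel}).
The second, which depends on the first, is an asymptotic formula for the
number of curves with a prescribed number of rational points (Theorem~\ref{main}).

\bigskip
By the \emph{mass} of a collection of objects over $\FF_p$ we mean the sum of
$1/\#\Aut$ over their isomorphism classes. The curves of genus $3$ have mass
asymptotic to $p^6$. Let $\cN(t)$ be the mass of those with exactly $p+1-t$ points.
Katz and Sarnak \cite{KS} showed that for $p\to\infty$ the quantity $t/\sqrt p$ is
distributed like the trace of a random element of $\mathrm{USp}(6)$; we write
$\delta_\infty$ for the density of this trace. Their theorem evaluates
sums of $\cN(t)$ over long intervals. It says nothing about a single $t$, not even
that $\cN(t)$ is nonzero.

Bergstr\"om, Howe, Lorenzo Garc\'{\i}a and Ritzenthaler \cite{BHLR} raised the
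problem of pointwise convergence in genus at least $3$. Ballini, Lombardo and Verzobio
\cite{BLV} pointed out that the residue classes of $t$ must be taken into account.
Following Gekeler's formula for elliptic curves \cite{Gek}, they conjectured that the
distribution is given by a product of local densities. For a prime $\ell\neq p$ let
$G_p(\ZZ/\ell^j)$ be the set of elements of $\GSp(6,\ZZ/\ell^j)$ with multiplier $p$ and put
$$
\delta_\ell(t)=\lim_{j\to\infty}\ \ell^j\,
\frac{\#\{\gamma\in G_p(\ZZ/\ell^j):\Tr\gamma=t\}}{\#G_p(\ZZ/\ell^j)}\,.
$$
We confirm the prediction in genus $3$: for $p\to\infty$ we have, uniformly in $t$,
\begin{equation}\label{mainformula}
\cN(t)=p^{11/2}\Bigl(\delta_\infty(t/\sqrt p)\prod_{\ell\neq p}\delta_\ell(t)+o(1)\Bigr).
\end{equation}
As far as we know, no formula of this kind was known in any genus $g\geq3$.

The count of principally polarized abelian threefolds of trace $t$ comes down to an
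average of class numbers. Product formulas for the size of an isogeny class are due to
Gekeler in dimension $1$ and to Achter, Altu\u{g}, Garcia and Gordon \cite{AAGG} in
general, and averages of Gekeler's products were studied by David, Koukoulopoulos and
Smith \cite{DKS}. We carry out the corresponding analysis in
\S\S\ref{massformula}--\ref{count}.

The passage from abelian varieties to curves is where genus $3$ differs from genus $1$ and
$2$. A geometrically indecomposable principally polarized abelian threefold is a Jacobian
only up to a quadratic twist, and twisting changes the sign of $t$. This is Serre's
obstruction \cite{Lauter}. It is measured by the quadratic character of the value of the
Siegel modular form $\chi_{18}$, see \cite{LRZ}. Class numbers therefore give only
$\cN(t)+\cN(-t)$. To separate the two terms we need cancellation in a character sum over
the threefolds of trace $t$. These form a proportion of about $p^{-1/2}$ of all
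threefolds, and the usual estimates for character sums do not apply to such a set.

We use the fact that this set is stable under isogenies. Averaging over isogenies and
taking a high moment, in the manner of Vinogradov and Burgess, leads to complete character sums
involving products of Hecke translates of $\chi_{18}$ (\S\ref{isogeny}). Here the
Lang--Weil saving of $p^{-1/2}$ is just not enough, and we need the vanishing of a first
cohomology group. As in Zariski's work on cyclic multiple planes \cite{Zar}, this reduces to
a question modulo $2$ (\S\ref{charsum}): one has to know that a product of translates
does not become a square on the zero locus of another translate. We show this
by computing an order of vanishing at the boundary (\S\ref{hecke}), starting from the first
Fourier coefficient of $\chi_{18}$ as given by Cl\'ery, Faber and van der Geer \cite{CFvdG}.

Throughout, $p$ is a sufficiently large prime and $k$ is an algebraic closure of $\FF_p$.
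All estimates are uniform in $t$, and $o(1)$ refers to $p\to\infty$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Modular Form $\chi_{18}$ and Serre's Obstruction}

Let $\A$ be the moduli stack of principally polarized abelian threefolds, $\M$ that
of curves of genus $3$, and $\lambda$ the determinant of the Hodge bundle. The
product of the $36$ even theta constants is a cusp form $\chi_{18}$ of weight $18$.
Its divisor on $\A$ is the closure $H$ of the hyperelliptic locus, with multiplicity
one \cite{Igusa}. Ichikawa \cite{Ich} showed that $\chi_{18}$ can be normalized so that it
is defined over $\ZZ$ and its pullback to $\M$ is the square of a Teichm\"uller modular form
$\chi_9$ defined over $\ZZ$. By means of $\chi_9$ the stack $\M$ is identified with
the double cover of the indecomposable locus of $\A$ obtained by extracting a square root
of $\chi_{18}$, cf.~\cite{LRZ}. These statements hold over $\QQ$, hence also
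over $\FF_p$ for large $p$.

Put $q_j=e^{2\pi i\tau_{jj}}$ and let $u,v,w$ stand for $e^{2\pi i\tau_{12}}$,
$e^{2\pi i\tau_{13}}$, $e^{2\pi i\tau_{23}}$. By \cite[\S3]{CFvdG} the Fourier
expansion of $\chi_{18}$ is divisible by $(q_1q_2q_3)^2$, and the coefficient of this
monomial is a nonzero rational multiple of
\begin{equation}\label{fourier}
\Bigl(\frac{(u-1)(v-1)(w-1)}{uvw}\Bigr)^2P,\qquad
P=(\sigma_3-\sigma_1)^2+8\sigma_3-4\sigma_2,
\end{equation}
where the $\sigma_i$ are the elementary symmetric functions of $u,v,w$.
If we substitute
\begin{equation}\label{subst}
u=\frac{X_0X_1}{X_2X_3},\qquad v=\frac{X_0X_2}{X_1X_3},\qquad w=\frac{X_0X_3}{X_1X_2},
\end{equation}
then $P$ becomes $(X_0/X_1X_2X_3)^2$ times
\begin{equation}\label{factor}
\bigl((X_0+X_1)^2-(X_2+X_3)^2\bigr)\bigl((X_0-X_1)^2-(X_2-X_3)^2\bigr).
\end{equation}

For $A$ in $\A(\FF_p)$ let $\varepsilon(A)\in\{0,\pm1\}$ be the Legendre symbol of
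the value of $\chi_{18}$ at $A$. Since the weight is even, this does not depend on a
trivialization of $\lambda$. The characteristic polynomial of the Frobenius
endomorphism $\alpha$ of $A$ has the form
$$
f(x)=x^3h(x+p/x),\qquad h(y)=y^3-ty^2+by-c,
$$
where the roots of $h$ lie in $[-2\sqrt p,2\sqrt p]$. We refer to $h$ as the isogeny
class of $A$. We put
$$
M(h)=\sum_A\frac1{\#\Aut A},\qquad M_\varepsilon(h)=\sum_A\frac{\varepsilon(A)}{\#\Aut A},
$$
with $A$ running over the principally polarized threefolds in the class $h$.
The decomposable locus has dimension $4$, so the above description of $\M$ gives
\begin{equation}\label{curves}
\cN(t)=\sum_{b,c}\bigl(M(h)+M_\varepsilon(h)\bigr)+O(p^4).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hecke Translates of $\chi_{18}$}\label{hecke}

Let $N$ be odd with $3\leq N<p$ and let $Y=\A[N]$ be the moduli space over $k$ of
principally polarized abelian threefolds with a symplectic level $N$ structure. It is a
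smooth irreducible variety. The first three basis vectors span a maximal isotropic subgroup
$W\subset A[N]$. For a divisor $n$ of $N$ the quotient $A_n=A/W[n]$ is principally
polarized, and $A\mapsto A_n$ is a finite \'etale map $Y\to\A$. Let $F_n$ be the
pullback of $\chi_{18}$ under this map, viewed as a section of $\lambda^{18}$ by means of
the \'etale isogeny $A\to A_n$. We write $Z_n$ for its divisor and put
$F_S=\prod_{n\in S}F_n$. All these forms have even weight, so they have
well-defined classes modulo squares.

\begin{lemma}\label{irred}
The divisors $Z_n$ are reduced and irreducible, and $Y$ has no connected \'etale double cover.
\end{lemma}
\begin{proof}
The geometric $\ell$-adic monodromy group of the hyperelliptic locus is $\Sp(6,\ZZ_\ell)$
for every odd $\ell\neq p$, see \cite{AP}. For different $\ell$ these groups have no
simple quotient in common, so the monodromy modulo $N^2$ is the full symplectic group. The
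cover $A\mapsto A_n$ is connected and dominated by $\A[N^2]$. Hence the
inverse image of $H$ is irreducible, and it is reduced because the cover is \'etale.

The space $\A[N]$ has a smooth compactification over $\ZZ[1/N,\zeta_N]$ whose boundary
has relative normal crossings \cite{FC}. The second assertion may therefore be checked in
characteristic $0$. By the congruence subgroup property the fundamental group is
then the product of a profinite group of odd order and of the perfect groups
$\Sp(6,\ZZ_\ell)$ with $\ell\nmid N$.
\end{proof}

From now on $\Sigma$ is a set of divisors of $N$ none of which divides another.

\begin{proposition}\label{nonsquare}
Let $m\in\Sigma$ and let $S\subset\Sigma$ be a nonempty set of elements larger than $m$.
Then the restriction of $F_S$ to $Z_m$ is nonzero and is not a square in the function
field of $Z_m$. In particular, the $Z_n$ with $n\in\Sigma$ are distinct.
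\end{proposition}
\begin{proof}
It suffices to find a smooth point of $Z_m$, with values in some field, at which $F_S$ is
nonzero and not a square. Indeed, the local ring at such a point is normal.

Let $n$ be the least element of $S$ and $\zeta\in k$ a primitive $m$th root of unity.
Then $\zeta^n\neq1$ and $n-m\geq2$. In the field $k'=k((z))$ we put
$$
X_1=z,\qquad X_2=1+\frac{\zeta^n-1}{n}\,z^n(1+z),\qquad X_3=1,
$$
and we let $X_0=\zeta z\,(1+O(z^{n-m}))$ be the solution of
\begin{equation}\label{onZ}
X_0^m-X_1^m=X_2^m-X_3^m .
\end{equation}
Define $u,v,w$ by \eqref{subst}. Then $u$ has order $2$ in $z$, while $v-\zeta$ and $w-\zeta$
have order exactly $n-m$. So none of $u,v,w$ is a root of unity.

We evaluate \eqref{factor} at $(X_0^j,\dots,X_3^j)$ for $j\in S$. The first factor is
a unit. If $j>n$, then $X_2^j-X_3^j$ has order $n$ and $X_0^j-X_1^j$ has larger order, so the
second factor has order $2n$. For $j=n$ we have, modulo $z^{n+2}$,
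$$
X_0^n-X_1^n\equiv(\zeta^n-1)z^n,\qquad X_2^n-X_3^n\equiv(\zeta^n-1)z^n(1+z),
$$
so the second factor has order $2n+1$. The product over $j\in S$ of the values of
\eqref{fourier} at $(u^j,v^j,w^j)$ is thus a nonzero element of $k'$ of odd order.

Now put $q_1=q_2=q_3=s$. For any units $u,v,w$ of $k'[[s]]$, Mumford's construction
\cite{FC} gives a principally polarized abelian threefold over $k'((s))$ with these
periods. Over a Kummer extension of odd degree it has a level $N$ structure with
$W=\mu_N^3$. At this point $F_j$ equals, up to a factor in $k^*$, the Fourier series
of $\chi_{18}$ with all variables raised to the power $j$. This is $s^{6j}$ times a
power series in $s$ whose constant term is given by \eqref{fourier} at $(u^j,v^j,w^j)$.

For $j=m$ exactly one of the four linear factors of \eqref{factor} vanishes, by
\eqref{onZ}, and its derivative with respect to $X_0$ is nonzero. By Hensel's lemma we can
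change $X_0$ by a multiple of $s$ so that $F_m$ vanishes. Since the derivative remains
nonzero, we obtain a smooth point of $Z_m$. The value of $F_S$ there is a power of $s$
times a unit whose residue has odd order in $z$. It is not a square in $k'((s))$,
nor in an extension of odd degree.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Character Sum on $\A[N]$}\label{charsum}

For a nonempty subset $S$ of $\Sigma$ let $U=Y-\bigcup_{n\in S}Z_n$. The square root of
$F_S$ defines a character $\psi\colon\pi_1(U)\to\{\pm1\}$, hence a
$\QQ_2$-local system $\cL$ of rank one.

\begin{proposition}\label{H1}
We have $H^0(U,\cL)=H^1(U,\cL)=0$.
\end{proposition}
\begin{proof}
The character $\psi$ is ramified along each $Z_n$ with $n\in S$, so $H^0=0$.
Suppose that $\xi\colon\pi_1(U)\to\QQ_2(\psi)$ is a continuous cocycle that is not a
coboundary. Its restriction to $\ker\psi$ is then a nonzero homomorphism. After subtracting a
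coboundary and scaling, we may assume that $\xi$ vanishes on some element outside $\ker\psi$
and that $\xi(\ker\psi)=\ZZ_2$. Then $(\xi\bmod4,\psi)$ maps $\pi_1(U)$ onto the
dihedral group of order $8$.

This group has two further characters of order $2$, with product $\psi$. By
Lemma~\ref{irred} and purity, a double cover of $U$ is determined by the set of
those $Z_n$ along which it ramifies. So the two characters belong to $F_{S_1}$ and $F_{S_2}$
for a partition of $S$ into nonempty sets $S_1$ and $S_2$. We may assume that $m=\min S$
lies in $S_1$.

An inertia group at $Z_m$ is cyclic and not contained in $\ker\psi$, so it is generated by a
reflection. The decomposition group normalizes it and thus lies in the group generated
by this reflection and the centre. The latter group is the kernel of the character belonging to
$F_{S_2}$, because that character is unramified at $Z_m$. Hence $F_{S_2}$ is a square on
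$Z_m$, which contradicts Proposition~\ref{nonsquare}.
\end{proof}

We now fix three distinct odd primes $\ell_1,\ell_2,\ell_3$ and take
\begin{equation}\label{amplifier}
N=(\ell_1\ell_2\ell_3)^d,\qquad
\Sigma=\{\ell_1^{i_1}\ell_2^{i_2}\ell_3^{i_3}: i_1+i_2+i_3=d\}.
\end{equation}
In this section and the next, constants may depend on the $\ell_j$ but not on $d$ or $p$.
For a diagonal $\gamma\in\GSp(6,\ZZ/N)$ with multiplier $p$, let $Y_\gamma$ be the
form of $Y$ over $\FF_p$ whose points are threefolds with a level structure in which Frobenius
has matrix $\gamma$. The subgroup $W$ and the quotients $A_n$ are then defined over $\FF_p$.

\begin{proposition}\label{sum}
There is a constant $C$ such that, if $N<p$ and the exponents $e_n\geq0$ are not all even, then
$$
\sum_{A\in Y_\gamma(\FF_p)}\ \prod_{n\in\Sigma}\varepsilon(A_n)^{e_n}\ll N^Cp^5 .
$$
\end{proposition}
\begin{proof}
Let $S$ be the set of $n$ with $e_n$ odd. Let $\Phi$ be the product of $\chi_{18}$ and
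the norm of $F_\Sigma$ to level one. It is a nonzero cusp form of weight $N^{O(1)}$.
Let $U'\subset U$ and $U_0\subset\A[\ell_1]$ be the loci where $\Phi\neq0$.
The complement of $U'$ in $Y_\gamma$ lies over a divisor of degree $N^{O(1)}$ in the Satake
compactification of $\A$, so it has $O(N^{O(1)}p^5)$ rational points. The sum
over $U'(\FF_p)$ is the sum of the traces of Frobenius on $\cL$.

By Proposition~\ref{H1} and Poincar\'e duality, $H^{12}_c(U',\cL)$ vanishes and
$H^{11}_c(U',\cL)$ is a quotient of $H^{10}_c(U-U',\cL)$. By \cite{Del} all eigenvalues of
Frobenius on $H^*_c(U',\cL)$ have absolute value at most $p^5$. It remains to bound the
Betti numbers, for which we follow the method of Katz \cite{Katz2}.

The variety $U_0$ is smooth and affine. A fixed projectively normal embedding of the Satake
compactification of $\A[\ell_1]$ realizes it in an affine space of bounded dimension,
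with a bounded number of equations of degree $N^{O(1)}$. By \cite{Katz2} the Euler
characteristics of $U_0$ and of its linear sections are $O(N^{O(1)})$. The direct image
$\mathcal F$ of $\cL$ on $U_0$ is a local system of rank at most $N^{21}$. Its monodromy
group is finite, of order divisible only by primes dividing $\#\Sp(6,\ZZ/\ell_1\ell_2\ell_3)$, hence
prime to $p$. The Euler characteristic of $\mathcal F$ on each of these varieties
is therefore the rank times that of the variety \cite{Ill}.

On a smooth affine variety the cohomology of $\mathcal F$ vanishes above the dimension,
and below the dimension it injects into the cohomology of a general hyperplane
section \cite[\S3.4]{Katz1}. So the sum of the Betti numbers is at most the absolute
value of the Euler characteristic plus twice the corresponding sum for the section.
Induction on the dimension gives the bound $O(N^{O(1)})$.
\end{proof}

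%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Serre's Obstruction in an Isogeny Class}\label{isogeny}

We say that a prime $\ell\neq p$ \emph{splits} in the class $h$ if $f$ has six distinct
roots in $\FF_\ell$.

\begin{theorem}\label{cancel}
Fix $\eta>0$ and three distinct odd primes $\ell_1,\ell_2,\ell_3$. Let $\mathcal E$ be the set of
isogeny classes $h$ over $\FF_p$ in which these primes split and for which
$|M_\varepsilon(h)|>\eta M(h)$. Then
$$
\sum_{h\in\mathcal E}M(h)\leq p^{5+o(1)}.
$$
\end{theorem}
\begin{proof}
Take $d=\lfloor(\log p)^{3/4}\rfloor$ in \eqref{amplifier} and put
$r=\lceil3\log p/\log\log p\rceil$. Then $N$ and $\eta^{-2r}$ are both $p^{o(1)}$.
As $\#\Sigma\geq d^2/2$, we also have $(2r/\#\Sigma)^r\leq p^{-1}$.

For $h\in\mathcal E$ choose a diagonal $\gamma\in\GSp(6,\ZZ/N)$ with multiplier $p$ and
characteristic polynomial $f$. Every $A$ in the class $h$ has exactly $\varphi(N)^3$ level
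structures in which Frobenius is $\gamma$, and they all give the same $W$. The functor
$A\mapsto A_n$ is an equivalence of the groupoid of these $A$ with itself; an inverse is
obtained by using the three complementary eigenvalues. It therefore preserves masses, and
$$
M_\varepsilon(h)=\sum_A\frac{\bar\varepsilon(A)}{\#\Aut A}\qquad\text{with}\qquad
\bar\varepsilon(A)=\frac1{\#\Sigma}\sum_{n\in\Sigma}\varepsilon(A_n).
$$
H\"older's inequality and positivity now give
$$
\eta^{2r}\sum_{h\in\mathcal E}M(h)\leq
\varphi(N)^{-3}\sum_\gamma\sum_{A\in Y_\gamma(\FF_p)}\bar\varepsilon(A)^{2r}.
$$
Here $\gamma$ runs over the diagonal matrices with multiplier $p$ whose entries are distinct
modulo each $\ell_j$; there are at most $\varphi(N)^3$ of these.

We expand the $2r$th power. The proportion of terms in which every $n$ occurs an even number
of times is at most $(2r/\#\Sigma)^r$. To these we apply the trivial bound
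$\varphi(N)^{-3}\sum_\gamma\#Y_\gamma(\FF_p)\ll p^6$, which holds since a given threefold
occurs for at most $48^3$ matrices $\gamma$. To the other terms we apply Proposition~\ref{sum}.
The right hand side is thus $O(N^Cp^5)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Mass Formula}\label{massformula}

We need a version of the formula of \cite{AAGG} in which all principal polarizations
are counted together. Put
$$
R(h)=h(2\sqrt p)\,h(-2\sqrt p)=(4pt+c)^2-4p(4p+b)^2,\qquad \Delta=\disc(h)\,R(h).
$$
As a polynomial in $c$, the quantity $\Delta$ has degree $4$ and leading coefficient $-27$.
For an isogeny class, $\disc(h)$ and $R(h)$ are $O(p^3)$.

Write $G=\Sp(6)$ and let $G_p(\ZZ_\ell)$ be the set of symplectic similitudes with multiplier
$p$ and entries in $\ZZ_\ell$, where $\ell=p$ is allowed. Let $\omega$ be an invariant top form generating the canonical
bundle of $G$ over $\ZZ$. We transport it to the $G$-torsor $G_p$ over $\QQ$. If
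$\Delta\neq0$, the elements with characteristic polynomial $f$ form a smooth
subvariety $X_h$ of $G_p$, which carries the form $\omega_h=\omega/dt\,db\,dc$. We put
$$
\nu_\ell(h)=|p^6|_\ell\ \frac{\vol(X_h(\ZZ_\ell),\omega_h)}{\vol(G(\ZZ_\ell),\omega)}\,.
$$
For $\ell\neq p$ this is the density at $h$ of the distribution of $(t,b,c)$ on $G_p(\ZZ_\ell)$.
We put $\nu_\infty(h)=(2\pi p)^{-3}|\Delta|^{1/2}$ if the roots of $h$ lie in
$[-2\sqrt p,2\sqrt p]$, and $\nu_\infty(h)=0$ otherwise. This is a continuous compactly
supported function of $(t/p^{1/2},b/p,c/p^{3/2})$. By Weyl's integration formula it is the
corresponding density for $\mathrm{USp}(6)$.

\begin{lemma}\label{local}
For $\ell\neq p$ the function $\nu_\ell$ is the restriction of a continuous function of
$(p,t,b,c)\in\ZZ_\ell^*\times\ZZ_\ell^3$, and $\nu_\ell=1+O(1/\ell)$ with an absolute constant.
\end{lemma}
\begin{proof}
Consider the map $\GSp(6)\to\mathbb G_m\times\mathbb A^3$ given by the multiplier and
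$(t,b,c)$. Over $\QQ$ it is flat, and its fibres are reduced with rational singularities
\cite{St1,Hes}. We use two theorems on such maps between smooth varieties. First, the direct
image of a smooth compactly supported $\ell$-adic measure has a continuous density
\cite[Theorem~3.4]{AA}. Second, for large $\ell$ the number of points of a fibre modulo
$\ell^j$, divided by $\ell^{18j}$, differs from the same quantity for $j=1$ by
$O(1/\ell)$, uniformly in $j$ and in the fibre \cite[Theorem~A]{CGH}; here $18$ is the
relative dimension.

Modulo $\ell$ the semisimple elements of a fibre form one $G(\FF_\ell)$-orbit, with a connected
reductive centralizer $Z$ of rank $3$. The group $Z(\FF_\ell)$ has $\ell^{\dim Z-3}$ unipotent
elements \cite{St2}. Hence
$\nu_\ell=\ell^{\dim Z}/\#Z(\FF_\ell)+O(1/\ell)=1+O(1/\ell)$.
\end{proof}

\begin{lemma}\label{atp}
Let $\Delta\neq0$. Let $i_1$ be the index of $\ZZ_p[y]/(h)$ in its maximal order $\mathcal O$
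and let $i_2$ be the largest power of $p$ with $i_2^2\mid R(h)$. Then $\nu_p(h)\ll i_1i_2$.
\end{lemma}
\begin{proof}
The set $G_p(\ZZ_p)$ is a union of $O(p^6)$ cosets $\gamma_0G(\ZZ_p)$. In each of them $X_h$ is
a smooth subvariety of $G\subset\mathbb A^{36}$ of bounded degree, so its integral
points have volume $O(1)$ for the measure induced from $\ZZ_p^{36}$. Indeed, near each
point one of the coordinate projections to $\ZZ_p^{18}$ is an isometry, and the fibres of
these projections have boundedly many isolated points. At $\gamma$ the measure $|\omega_h|$
is $J$ times the induced measure, where $J$ is the index in $\ZZ_p^3$ of the image of the Lie
algebra $\mathfrak g(\ZZ_p)$ under the differential of $(t,b,c)$.

Put $\beta=\gamma+p\gamma^{-1}$ and $\kappa=\gamma-p\gamma^{-1}$. We may replace $(t,b,c)$
by the traces of $\beta^{j+1}$ for $j=0,1,2$. Their differentials are
$X\mapsto(j+1)\Tr(\beta^j\kappa X)$. The trace form on $\mathfrak g(\ZZ_p)$ is perfect, so $J$ is
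the index of $\ZZ_p[\beta]\kappa$ in its saturation. Since $\kappa^2=\beta^2-4p$, an element
$x\kappa$ of the saturation satisfies $x^2(\beta^2-4p)\in\mathcal O$. Such $x$ form a
lattice containing $\mathcal O$ with index at most $i_2$, because $\beta^2-4p$ has norm
$R(h)$. Hence $J\leq i_1i_2$.
\end{proof}

Suppose now that $\nu_\infty(h)\neq0$. Then $K=\QQ[x]/(f)$ is a product of $r\leq3$ CM fields,
with real subalgebra $K^+=\QQ[y]/(h)$. We put $L(s,h)=\zeta_K(s)/\zeta_{K^+}(s)$.
Products over primes are taken in increasing order.

\begin{proposition}\label{mass}
Let $\nu_\infty(h)\neq0$. For $\ell\nmid2\Delta$ the number $\nu_\ell(h)$ is the Euler factor of
$L(1,h)$ at $\ell$. If $h$ is irreducible, then
$$
M(h)=p^3\,\nu_\infty(h)\prod_\ell\nu_\ell(h).
$$
In general $M(h)$ is at most $8$ times the right hand side, and $M(h)\leq p^{3+o(1)}i_1i_2$.
\end{proposition}
\begin{proof}
Let $T$ be the norm one torus of $K/K^+$. It is the stabilizer in $G$ of any point of $X_h$.
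Let $\omega_0$ be the wedge product of the logarithmic differentials of a basis of its
characters. On a maximal torus $dt\,db\,dc=\pm\Delta^{1/2}\omega_0$, and the Weyl
discriminant is $\pm p^{-6}\Delta$. Weyl's integration formula gives
$\omega/\omega_h=\pm p^6\omega_T$, where $\omega_T=\Delta^{-1/2}\omega_0$ is defined
over $\QQ$. With volumes taken for $\omega_T$ we find
\begin{equation}\label{orbits}
\nu_\ell(h)=\sum_\gamma\frac1{\vol(T_\gamma)},\qquad
p^3\nu_\infty(h)=\frac1{\vol(T(\RR))}.
\end{equation}
Here $\gamma$ runs over the $G(\ZZ_\ell)$-orbits in $X_h(\ZZ_\ell)$, and
$T_\gamma\subset T(\QQ_\ell)$ is the stabilizer. If $\ell\nmid2\Delta$, then
$\ZZ_\ell[\gamma,p\gamma^{-1}]$ is \'etale. There is then one orbit, with
$\vol(T_\gamma)=\#T(\FF_\ell)/\ell^3$. This gives the first assertion.

Call a choice of one orbit for every $\ell$ a \emph{genus}. A principally polarized $A$ in the
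class $h$ determines a genus, by the action of Frobenius on its Tate modules and on its
Dieudonn\'e module; over the prime field the latter action is linear. By Honda--Tate theory
the class contains a polarized abelian variety $(A_0,\theta_0)$, with endomorphism algebra $K$.
Up to polarized quasi-isogeny the members of the class are the $(A_0,\theta_0\xi)$, with
$\xi\in K^+$ totally positive and taken modulo norms from $K$. Likewise the
$G(\QQ_\ell)$-orbits in $X_h(\QQ_\ell)$ correspond to invertible elements
$\xi_\ell\in K^+\otimes\QQ_\ell$ modulo norms. By class field theory a collection
$(\xi_\ell)$ comes from at most one $\xi$, and it does so precisely when the product
of its norm residue symbols is $1$ in each factor of $K$.

If a genus $(\gamma_\ell)$ satisfies this condition, then by Tate's theorem its members form the
groupoid $T(\QQ)\backslash T(\mathbb A_f)/\prod T_{\gamma_\ell}$. The Tamagawa number of
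$T$ is $2^r$, see \cite{Ono}, so this groupoid has mass
$$
2^r\vol(T(\RR))^{-1}\prod_\ell\vol(T_{\gamma_\ell})^{-1}.
$$
Summing over all genera and using \eqref{orbits} we obtain the inequality with the factor~$8$.
Now let $r=1$. Changing the sign of the symplectic form at all $\ell$ is an
involution on genera that preserves the stabilizers. It multiplies the product of the
symbols by $-1$, since $K^+$ has three real places. So exactly half of the sum occurs,
and the formula follows. The last bound follows from Lemmas~\ref{local} and~\ref{atp} and the standard
estimate $L(1,h)\leq p^{o(1)}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Isogeny Classes with a Repeated Eigenvalue}

For the classes with $\Delta=0$ a crude count suffices. Put $D_a=4p-a^2$ and let $e$ be prime
to $p$. If Frobenius acts as a scalar on the $e$-torsion of an elliptic curve of trace $a$, then
$e^2\mid D_a$. By Deuring's theory the number of such curves is at most the Kronecker
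class number of $-D_a/e^2$, see \cite{Schoof}, hence at most $p^{1/2+o(1)}/e$.

\begin{lemma}\label{glue}
Let $m<p$ and let $V$ be a Galois module over $\FF_p$ with underlying group $(\ZZ/m)^2$.
There are at most $p^{1/2+o(1)}m^2\gcd(m,D_a)$ pairs consisting of an elliptic curve $E$ of trace
$a$ and a homomorphism of Galois modules $E[m]\to V$.
\end{lemma}
\begin{proof}
Let $e$ be the largest divisor of $m$ such that Frobenius is scalar on $E[e]$. Then $E[m]$ has
a submodule with one generator and with quotient cyclic of order $e$. So there are
at most $m^2e^2$ homomorphisms. Multiply by $p^{1/2+o(1)}/e$ and sum over the divisors $e$ of
$\gcd(m,D_a)$.
\end{proof}

Let $E_a$ be an elliptic curve of trace $a$ whose endomorphism ring over $\FF_p$ is $\ZZ[\alpha]$.
Let $B$ be isogenous to $E_a^g$ and carry a polarization of degree $d^2$. Pulling back the
polarization defines a positive definite quadratic form on $\Hom(E_a,B)$. By Tate's theorem the
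completions of this lattice are the Tate modules and the Dieudonn\'e module of $B$, and up to
a unit the bilinear form is $\langle x,(\alpha-\bar\alpha)y\rangle$. Its determinant is
therefore $d^2D_a^g$. By Minkowski's theorem the form takes a nonzero value
\begin{equation}\label{mink}
\ll d^{1/g}p^{1/2}.
\end{equation}

\begin{lemma}\label{surfaces}
For $d\ll\sqrt p$ there are at most $p^{11/4+o(1)}$ polarized abelian surfaces $B$ of
degree $d^2$ that are isogenous to $E_a^2$.
\end{lemma}
\begin{proof}
Choose $E_a\to B$ as in \eqref{mink}. Let $E'$ be its image, $n$ the degree of $E_a\to E'$,
and $m$ the multiple of the principal polarization induced on $E'$. Then $mn\ll p^{3/4}$.
For given $n$ there are at most $np^{o(1)}$ choices for $E'$. Put $E''=B/E'$.
The adjoint $B\to E'$ of the inclusion and the quotient map define an isogeny $B\to E'\times E''$
with kernel $E'[m]$. On Tate modules its image is described by a homomorphism
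$E''[m]\to E'[m]$. These data determine $B$, and together with $d$ they determine the
polarization. By Lemma~\ref{glue} the number of surfaces is at most
$$
p^{1/2+o(1)}\sum_{mn\ll p^{3/4}}n\,m^2\gcd(m,D_a)\leq p^{11/4+o(1)}.\qedhere
$$
\end{proof}

\begin{proposition}\label{degenerate}
The sum of $M(h)$ over the classes of trace $t$ with $\Delta=0$ is at most $p^{21/4+o(1)}$.
\end{proposition}
\begin{proof}
Suppose that the polarization of $A$ induces $d$ times the principal polarization on an
elliptic curve $E\subset A$. The complementary surface $B$ then has a polarization of degree $d^2$
with kernel $E\cap B=E[d]$. Moreover, $A$ is determined by $B$, $E$ and an antisymplectic
identification of $E[d]$ with this kernel. There are two kinds of classes with $\Delta=0$.

First let $h=(y-a)^2(y-a')$. We can choose $E$ of trace $a'$ with $d\ll\sqrt p$ and
$d\mid a-a'$. For $a=a'$ this follows from \eqref{mink}, and otherwise it holds because $a-a'$ kills
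$E\cap B$. Given $a$ and $d$ there are $O(\sqrt p/d)$ values of $a'$, and
$\gcd(d,D_{a'})=\gcd(d,D_a)$. By Lemmas~\ref{glue} and~\ref{surfaces} the total number of
threefolds is at most
$$
\sum_a\sum_{d\ll\sqrt p}p^{11/4+o(1)}\cdot p\,d\gcd(d,D_a)\leq p^{21/4+o(1)}.
$$

Next let $h=(y^2-4p)(y-t)$ and take $E$ of trace $t$. On $B$ we have $\alpha=\bar\alpha$, so $2\alpha-t$ kills
$E[d]$ and $d^2\mid D_t$. Frobenius is scalar on $E[e]$ for $e=d/\gcd(d,2)$. This leaves
at most $p^{1/2+o(1)}/d$ choices for $E$ and $d^3$ for the identification. A cyclic subgroup of
order $e$ of $E[d]$ is rational, and the quotient $B'$ of $B$ by it has a polarization of degree at most
$4$. There are $O(p^3)$ such $B'$. The surface $B$ is determined by the dual cyclic subgroup, which lies
in $V_+$, where $V_\pm$ is the kernel of $2\alpha\mp t$ on the $e$-torsion of the dual of $B'$.

On Tate modules $2\alpha+t$ has determinant $D_t^2$ and its elementary divisors divide $D_t$.
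Hence $\#V_-\geq e^2$. As $4$ kills $V_+\cap V_-$, we get $\#V_+\ll e^2$, so $V_+$ has at most
$ep^{o(1)}$ cyclic subgroups of order $e$. For each of the $p^{o(1)}$ values of $d$ we thus
find at most $p^{7/2+o(1)}d^3\leq p^{5+o(1)}$ threefolds.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curves with a Given Number of Points}\label{count}

We fix $t$ with $|t|\leq6\sqrt p$ and let $(b,c)$ run over the box $|b|\leq12p$, $|c|\leq8p^{3/2}$.
It contains all isogeny classes of trace $t$. For an odd prime $\ell\neq p$ put
$$
a_\ell(h)=\sum_{y\in\FF_\ell,\ h(y)=0}\Bigl(\frac{y^2-4p}{\ell}\Bigr).
$$
If $\ell\nmid\Delta$, this is the $\ell$th coefficient of $L(s,h)$. For fixed $b$ every $y$
is a root for exactly one $c$ modulo $\ell$, so the mean of $a_\ell(h)$ over $c$ is $-1/\ell$.
For $\ell\geq5$ at most four classes $c$ have $\ell\mid\Delta$, and on the other classes
$\nu_\ell=1+a_\ell/\ell+O(\ell^{-2})$. With Lemma~\ref{local} we obtain
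\begin{equation}\label{delta}
\delta_\ell(t)=\int_{\ZZ_\ell^2}\nu_\ell\,db\,dc=1+O(\ell^{-2}).
\end{equation}
We compare $M(h)$ with the truncated product
$$
M_z(h)=p^3\,\nu_\infty(h)\prod_{\ell\leq z}\nu_\ell(h)\ll p^3(\log z)^{O(1)}.
$$

\begin{proposition}\label{truncate}
For fixed large $z$ we have, with an absolute implied constant,
$$
\sum_{b,c}|M(h)-M_z(h)|\ll\bigl(z^{-1/3}+o(1)\bigr)\,p^{11/2}.
$$
\end{proposition}
\begin{proof}
We first discard $o(p^{5/2})$ pairs $(b,c)$, of total mass $o(p^{11/2})$.

There are $O(p^{3/2})$ pairs with $p\mid\Delta$. Those with $\Delta=0$ are covered by
Proposition~\ref{degenerate}. For the others $i_1,i_2\leq p$, since $\disc(h)$ and $R(h)$ are
$O(p^3)$. If $i_2=p$, then $p$ divides $b$ and $c$, which leaves $O(p^{1/2})$ pairs.
Apart from the $O(1)$ pairs with $c=0$, these have $i_1=1$ by Eisenstein's criterion.
If $i_1=p$, then $p^2\mid\disc(h)$. Now $\disc(h)$ is quadratic in $c$ with discriminant
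$16(t^2-3b)^3$. So there are at most two values of $c$ for each $b$, except for $O(1)$ values of $b$ with
$O(p^{1/2})$ values of $c$. By Proposition~\ref{mass} the classes with
$p\mid\Delta\neq0$ have total mass at most $p^{5+o(1)}$. All remaining classes satisfy
$M(h)\leq p^{3+o(1)}$.

For a large prime $\ell\neq p$, a proportion $1/3+O(1/\ell)$ of the pairs modulo $\ell$ give an
irreducible $h$. By Weil's bound, each of the eight sign patterns is taken by the Legendre symbols of
the $y_i^2-4p$ for $\ell^2/8+O(\ell^{3/2})$ triples with $y_1+y_2+y_3=t$. In particular,
\begin{equation}\label{split}
\text{$\ell$ splits for a proportion $1/48+O(\ell^{-1/2})$ of the pairs modulo $\ell$.}
\end{equation}
The Galois group of $f$ acts by signed permutations on the three differences
$\alpha_i-\bar\alpha_i$, and $L(s,h)$ is the $L$-function of this representation $\rho$.
We apply the large sieve \cite{Gal} with the primes up to $\sqrt p$. For all but
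$O(p^2\log p)$ pairs, the group permutes the three axes transitively and contains a diagonal
element that is not scalar. Then $h$ and $\rho$ are irreducible. We discard the other pairs.

Being induced from a cubic field, $\rho$ corresponds to a cuspidal representation of
$\mathrm{GL}(3)$ over $\QQ$, see \cite{JPSS}. These representations satisfy the Ramanujan conjecture and have
the same component at infinity, and their number and conductors are $p^{O(1)}$. For such a
family Kowalski and Michel \cite[Theorem~2]{KM} bound the total number of zeros with
$\mathrm{Re}\,s\geq1-\eta\geq3/4$ and $|\mathrm{Im}\,s|\leq\log p$ by $(\log p)^{O(1)}p^{O(\eta)}$.
We fix $\eta>0$ so that this is $O(p^{1/2})$. A given $\rho$ comes from $O(1)$ cubic fields, and each
of them has $O(p)$ integers of trace $t$ with conjugates bounded by $2\sqrt p$. Discarding
$O(p^{3/2})$ further pairs, we may thus assume that $L(s,h)$ has no zero in this region.

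Write $\log L(s,h)=\sum\lambda_nn^{-s}$ and put $x=(\log p)^{4/\eta}$. By the Borel--Carath\'eodory
theorem, $\log L(s,h)\ll\log p$ for $\mathrm{Re}\,s\geq1-\eta/2$ and $|\mathrm{Im}\,s|\leq\log p-2$.
Shifting the corresponding part of the contour, we find
$$
\sum_n\frac{\lambda_n}n\,e^{-n/x}=\frac1{2\pi i}\int_{\mathrm{Re}\,s=1}\log L(1+s,h)\,\Gamma(s)\,x^s\,ds
=\log L(1,h)+o(1).
$$
The integer $\Delta$ has $O(\log p)$ prime factors. So Proposition~\ref{mass} and
Lemma~\ref{local} show that $\log(M(h)/M_z(h))=R_1+O(R_2+1/z)+o(1)$, where
$$
R_1=\sum_{z<\ell\leq x^2}\frac{a_\ell(h)}\ell\,e^{-\ell/x},\qquad
R_2=\sum_{z<\ell\leq x^2,\ \ell\mid\Delta}\frac1\ell\,.
$$

Let $R$ be a fixed linear combination of $R_1$ and $R_2$, considered on the whole box. For fixed $b$ it
is a sum over $\ell$ of functions of $c$ modulo $\ell$, of size $O(1/\ell)$ and mean $O(\ell^{-2})$.
If these functions were independent, then $R^2$ would have mean $O(1/z)$ and $e^R$ would have mean $O(1)$.
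By the Chinese remainder theorem, the moments of $R$ of order up to $\log\log p$ agree with those
of the independent model up to $O(1/p)$. Since $R\ll\log\log x$, the Taylor polynomial of that
order approximates $e^R$ up to $o(1)$. Hence both estimates hold on the box, up to $o(1)$.
From $|e^y-1|\leq|y|e^{|y|}$ and the Cauchy--Schwarz inequality we conclude that the sum of $|M(h)/M_z(h)-1|$
over the remaining classes is $\ll(z^{-1/2}+o(1))p^{5/2}$. The bound for $M_z(h)$ completes the proof.
\end{proof}

\begin{theorem}\label{main}
For $p\to\infty$ the mass of the curves of genus $3$ over $\FF_p$ with exactly $p+1-t$ points is
$$
\cN(t)=p^{11/2}\Bigl(\delta_\infty(t/\sqrt p)\prod_{\ell\neq p}\delta_\ell(t)+o(1)\Bigr),
$$
uniformly in $t\in\ZZ$. The same formula holds for the nonhyperelliptic curves, and for
the principally polarized abelian threefolds of trace $t$.
\end{theorem}
\begin{proof}
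The functions $\nu_\infty$ and $\nu_\ell$ are uniformly continuous. For fixed $z$ we therefore have
$$
\sum_{b,c}M_z(h)=p^{11/2}\Bigl(\delta_\infty(t/\sqrt p)\prod_{\ell\leq z}\delta_\ell(t)+o(1)\Bigr).
$$
Letting $z$ grow and using \eqref{delta} and Proposition~\ref{truncate}, we obtain the formula for
$\sum_{b,c}M(h)$. This is the statement about abelian threefolds.

By \eqref{curves} it remains to show that $\sum_{b,c}|M_\varepsilon(h)|=o(p^{11/2})$. Let $\eta>0$.
Choose $z$ so that the sum in Proposition~\ref{truncate} is at most $\eta p^{11/2}$ for large $p$.
By \eqref{split} we can then choose $z'$, independently of $p$ and $t$, so that the classes in which fewer
than three odd primes up to $z'$ split contribute at most $\eta p^{11/2}$ to $\sum M_z(h)$.
These classes have mass at most $2\eta p^{11/2}$. To the other classes we apply Theorem~\ref{cancel},
once for each triple of odd primes up to $z'$. This gives
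$$
\sum_{b,c}|M_\varepsilon(h)|\leq2\eta\,p^{11/2}+\eta\sum_{b,c}M(h)+p^{5+o(1)},
$$
and $\eta$ is arbitrary. Finally, the hyperelliptic curves have mass $O(p^5)$.
\end{proof}

\begin{corollary}
Let $x<6$. If $p$ is sufficiently large, then for every integer $t$ with $|t|\leq x\sqrt p$
there is a smooth plane quartic over $\FF_p$ with exactly $p+1-t$ points.
\end{corollary}
\begin{proof}
The density $\delta_\infty$ is continuous and positive on $(-6,6)$. In view of \eqref{delta} it suffices
to bound each $\delta_\ell(t)$ from below, independently of $p$ and $t$. Take a block diagonal
element of $G_p(\ZZ_\ell)$ of trace $t$ whose three blocks have the form
$\left(\begin{smallmatrix}0&-p\\1&s\end{smallmatrix}\right)$. Varying $s$ shows that the trace
map is smooth at this element modulo $\ell$. Hence $\delta_\ell(t)\geq\ell/\#G(\FF_\ell)$.
\end{proof}

\begin{remark}
We have used that the ground field is prime, both in the mass formula and in the estimates at $p$, and we
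make no claim for other finite fields. The error term in \eqref{mainformula} is too coarse
to detect the asymmetry between $t$ and $-t$ studied in \cite{BHLR}, which is expected to have
relative size $p^{-1/2}$.
\end{remark}

\end{document}
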